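\documentclass[leqno,a4paper,10pt]{article}

\usepackage{amsfonts,amsmath,amssymb,amsthm,mathrsfs,bm}
\usepackage{hyperref}

\swapnumbers
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Der}{D}
\newcommand{\Real}[1]{\mathbf{R}^{#1}}
\newcommand{\Haus}[1]{\mathscr{H}^{#1}}
\newcommand{\Leb}[1]{\mathscr{L}^{#1}}
\newcommand{\rect}[1]{(\mathscr{H}^{#1},#1)}
\newcommand{\updens}{\bm{\Theta}^{\ast m}}
\newcommand{\eps}{\varepsilon}

\title{Second order rectifiability of varifolds\\ by entropic optimal transport}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Santilli's theorem that the support of a varifold with bounded generalized mean curvature and density bounded away from zero is rectifiable of class $\mathcal{C}^{2}$. Testing the first variation with the gradient of an entropic transport potential, we find that the varifold lies, locally and almost everywhere, in the singular set of one convex function. The only result taken from varifold theory is the monotonicity formula. The argument shows more generally that, for every varifold of locally bounded first variation, the set of points of positive density is rectifiable of class $\mathcal{C}^{2}$.
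\end{abstract}

\paragraph{\small MSC-classes 2020.}{\small 49Q15, 49Q22, 28A75, 26B25.}
\paragraph{\small Keywords.}{\small varifold, second order rectifiability, entropic optimal transport, convex function.}

\section{Introduction}

Let $1 \leq m < n$ be integers and let $\Omega \subseteq \Real{n}$ be open. An $m$ dimensional varifold $V$ in $\Omega$ is a Radon measure on the set of pairs $(x,T)$, with $x \in \Omega$ and $T$ an $m$ dimensional subspace of $\Real{n}$. Its regularity is governed by the relation between its weight $\|V\|$ and its first variation $\delta V$. Allard \cite[5.5]{All72} proved that, if the total variation $\|\delta V\|$ is a Radon measure, then the part of $V$ with positive density is carried by countably many submanifolds of class $\mathcal{C}^{1}$. Since $\delta V$ encodes the mean curvature, one expects a second derivative as well. We call a set \emph{countably $\rect{m}$ rectifiable of class $2$} if, up to an $\Haus{m}$ null set, it is contained in a countable union of $m$ dimensional submanifolds of class $\mathcal{C}^{2}$ of $\Real{n}$.

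For \emph{integral} varifolds this expectation was confirmed by Menne \cite[Theorem 1]{Men13}, after work of Sch\"atzle \cite{Sch04,Sch09}; in the stationary integral case see also \cite{BDF25}. Menne's proof approximates the varifold by multiple-valued functions, and for this the density has to be an integer. The first result for real densities is the following theorem of Santilli \cite{San21}.

\begin{Theorem}\label{main}
Let $1 \leq m < n$ be integers, $0 \leq h < \infty$ and $\theta > 0$. Let $V$ be an $m$ dimensional varifold in an open set $\Omega \subseteq \Real{n}$ such that
\begin{enumerate}
\item $\|\delta V\| \leq h \|V\|$,
\item $\bm{\Theta}^{m}(\|V\|,x) \geq \theta$ for $\|V\|$ almost all $x \in \Omega$.
\end{enumerate}
Then $S = \spt \|V\|$ is countably $\rect{m}$ rectifiable of class $2$.
\end{Theorem}

The proof in the arXiv version of \cite{San21} combines the curvature theory of arbitrary closed sets \cite{San20a}, White's maximum principle \cite{Whi16}, a Lusin (N) property and a coarea formula for the normal bundle \cite{San20b}, an Alexandrov--Bakelman--Pucci estimate modelled on \cite{Tru89}, and the stratification theorem of \cite{MS19}. Maximum principles also underlie the anisotropic results in codimension one of \cite{KS25}. The purpose of this paper is to give a short proof of \ref{main} that uses none of these tools. The bounds $h$ and $\theta$ serve only to show that the density is positive at every point of $S$, so that we actually prove the following.

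\begin{Theorem}\label{general}
Let $1 \leq m < n$ be integers and let $V$ be an $m$ dimensional varifold in an open set $\Omega \subseteq \Real{n}$ such that $\|\delta V\|$ is a Radon measure. Then
\begin{equation*}
P = \Omega \cap \{x : \updens(\|V\|,x) > 0\}
\end{equation*}
is countably $\rect{m}$ rectifiable of class $2$.
\end{Theorem}

Here is an outline of the argument. After a localization, $\|V\|$ is a probability measure on the unit ball. For $\eps > 0$ we couple it with the normalized Lebesgue measure $\nu$ on that ball by a kernel
\begin{equation*}
p(x,y) = \exp\big(\eps^{-2}(x \bullet y - f(x) - g(y))\big),
\end{equation*}
whose integral in either variable equals $1$. Thus every point $x$ carries a probability density $p(x,\cdot)$, and the covariance of this density is $\eps^{2}\Der^{2}f(x)$. We establish three facts.
\begin{enumerate}
\item For most $(x,T)$, the density $p(x,\cdot)$ has width at most of order $\eps$ in the $m$ directions of $T$. This comes from evaluating $\delta V$ on $\nabla f$.
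\item Outside a set of small probability, $p$ is at most of order $\eps^{-m}$. This comes from the isoperimetric inequality for the varifolds $p(\cdot,y)V$.
\item As $\eps \to 0$ along a sequence, $p(x,\cdot)$ concentrates on the subdifferential at $x$ of a convex function, the limit of the functions $f$.
\end{enumerate}
By the first two facts, a density of total mass $1$ has no room to become thin in one more direction. By the third, the subdifferential then has dimension at least $n-m$. The points where a convex function has such a large subdifferential form a set which is rectifiable of class $2$, for elementary reasons.

The ingredients in section \ref{preliminaries} are all known. The isoperimetric inequality is Allard's \cite[7.1]{All72}, the description of the singular sets of convex functions is due to Zaj\'{\i}\v{c}ek \cite{Zaj79} and Alberti \cite{Alb94}, and the kernel $p$ is the solution of the Schr\"odinger system. We include their short proofs. Our last step plays the role that \cite{MS19} plays in \cite{San21}, with subgradients in place of touching balls. The idea of transporting the measure of a submanifold to a ball of the ambient space is taken from Brendle and Eichmair \cite{BE23}, and Serre \cite{Ser18} tested divergence-free positive tensors against convex transport potentials. The closest works to ours in method are those of Tsiamis \cite{Tsi26} and Santilli \cite{San26}, who prove sharp isoperimetric inequalities for varifolds by optimal transport. Both take second order rectifiability as an input.

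What we add is Lemma \ref{main lemma}, where the transport produces the rectifiability. To our knowledge Theorem \ref{general} is new for non-integral varifolds; its conclusion still appears as a hypothesis in \cite{San26}. It also contains the covering assertion of \cite[Theorem 1]{Men13}. We do not recover two further results of the earlier papers, which are not part of \ref{main}: the identification of the mean curvature of the covering submanifolds in \cite{Men13}, and the existence of touching balls at almost every point of $S$ in \cite{San21}.

\section{Notation and preliminary results}\label{preliminaries}

Our notation mostly follows \cite{Fed69}. We write $\mathbf{U}(a,r)$ and $\mathbf{B}(a,r)$ for open and closed balls, $\bullet$ for inner products, $\bm{\alpha}(k)$ for the volume of the unit ball of $\Real{k}$, and $T_{\natural}$ for the orthogonal projection onto $T \in \mathbf{G}(n,m)$. The upper density of a Radon measure $\mu$ is the Borel function
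\begin{equation*}
\updens(\mu,x) = \limsup_{r \to 0} \frac{\mu(\mathbf{B}(x,r))}{\bm{\alpha}(m) r^{m}}.
\end{equation*}
Throughout, $B = \mathbf{B}(0,1) \subseteq \Real{n}$, and $\nu$ is the restriction of $\bm{\alpha}(n)^{-1}\Leb{n}$ to $B$.

Besides Besicovitch's covering theorem, Schauder's fixed point theorem and the Arzel\`a--Ascoli theorem, we quote three classical results.
\begin{enumerate}
\item[(A)] \emph{Monotonicity formula} \cite[5.1(3)]{All72}. Let $V$ be an $m$ dimensional varifold in $\Omega$ such that $\|\delta V\|$ is a Radon measure, $\mathbf{U}(a,R) \subseteq \Omega$ and $0 \leq \kappa < \infty$. If $\|\delta V\|(\mathbf{B}(a,r)) \leq \kappa \|V\|(\mathbf{B}(a,r))$ for $0<r<R$, then $e^{\kappa r} r^{-m}\|V\|(\mathbf{B}(a,r))$ is nondecreasing in $r$ for $0<r<R$.
\item[(B)] \emph{Density theorem} \cite[2.10.19(3)]{Fed69}. If $\mu$ is a Radon measure, $\mu(E)=0$ and $\updens(\mu,x)>0$ for all $x \in E$, then $\Haus{m}(E)=0$.
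\item[(C)] \emph{Lusin property of convex functions.} If $\phi : \Real{m} \to \Real{}$ is convex, there are functions $\phi_{1},\phi_{2},\ldots$ of class $\mathcal{C}^{2}$ on $\Real{m}$ such that the sets $\{u : \phi(u) = \phi_{j}(u)\}$ cover $\Leb{m}$ almost all of $\Real{m}$. This follows from Alexandrov's theorem and Whitney's extension theorem; see \cite{Alb94} or the introduction of \cite{AH21}.
\end{enumerate}

\subsection{Varifolds}

The first variation of $V$ is given by $\delta V(X) = \int \Der X(x) \bullet T_{\natural}\, dV(x,T)$ for smooth vector fields $X$ with compact support in $\Omega$. If $\Omega = \Real{n}$ and $\spt\|V\|$ is compact, a cutoff shows that $|\delta V(X)| \leq \|\delta V\|(\Real{n}) \sup |X|$ for all bounded smooth $X$.

Suppose that $\|\delta V\|$ is a Radon measure, that $\varphi \geq 0$ is smooth on $\Real{n}$, and that either $\Omega = \Real{n}$ or $\spt \varphi$ is a compact subset of $\Omega$. We denote by $\varphi V$ the varifold in $\Real{n}$ obtained by multiplying $V$ by $\varphi(x)$. The product rule gives
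$\delta(\varphi V)(X) = \delta V(\varphi X) - \int T_{\natural}(\nabla \varphi) \bullet X \, dV$, hence
\begin{equation}\label{product}
\|\delta(\varphi V)\|(\Real{n}) \leq \int \varphi \, d\|\delta V\| + \int |T_{\natural}(\nabla \varphi(x))| \, dV(x,T).
\end{equation}
By the continuity of $\varphi$,
\begin{equation}\label{density}
\updens(\|\varphi V\|,x) = \varphi(x)\, \updens(\|V\|,x) \quad \textrm{if $\varphi(x)>0$.}
\end{equation}

\begin{Lemma}[Allard's isoperimetric inequality]\label{isoperimetric}
There is $\gamma = \gamma(m,n) < \infty$ with the following property. If $W$ is an $m$ dimensional varifold in $\Real{n}$ with $\|W\|(\Real{n}) = 1$ and $\|\delta W\|(\Real{n}) < \infty$, and $0 < \lambda < \infty$, then
\begin{equation*}
\|W\|\{a : \updens(\|W\|,a) \geq \lambda\} \leq \gamma \lambda^{-1/m} \|\delta W\|(\Real{n}).
\end{equation*}
\end{Lemma}

\begin{proof}
Define $R$ by $\bm{\alpha}(m)\lambda R^{m} = 3$. If $\updens(\|W\|,a) \geq \lambda$, there is $0<r<R$ with
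\begin{equation*}
\|W\|(\mathbf{B}(a,r)) < R\, \|\delta W\|(\mathbf{B}(a,r)),
\end{equation*}
since otherwise (A) with $\kappa = 1/R$ would give $\bm{\alpha}(m)\lambda \leq e R^{-m}$, that is $3 \leq e$. By Besicovitch's theorem, the set in question is covered by $\beta(n)$ countable families of such balls, each family being disjointed. So its measure is at most $\beta(n) R \|\delta W\|(\Real{n})$.
\end{proof}

\subsection{Singular sets of convex functions}

The subdifferential of a convex function $f : \Real{n} \to \Real{}$ at $x$ is the nonempty convex set
\begin{equation*}
\partial f(x) = \Real{n} \cap \{y : f(z) \geq f(x) + (z-x) \bullet y \;\textrm{ for all $z \in \Real{n}$}\}.
\end{equation*}
Its dimension is that of its affine hull.

\begin{Lemma}[Zaj\'{\i}\v{c}ek, Alberti]\label{convex}
If $f : \Real{n} \to \Real{}$ is convex, then $\{x : \dim \partial f(x) \geq n-m\}$ is contained in a Borel set $\Gamma$ which is countably $\rect{m}$ rectifiable of class $2$.
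\end{Lemma}

\begin{proof}
Let $k = n-m$. If $\dim \partial f(x) \geq k$, the projection of $\partial f(x)$ onto one of the $k$ dimensional coordinate planes has interior points in that plane. There are finitely many such planes, so it suffices to consider the points $x = (u_{0},w_{0}) \in \Real{m} \times \Real{k}$ for which this holds for the projection $Q$ of $\partial f(x)$ onto $\Real{k}$. Put
\begin{equation*}
\phi_{b}(u) = \inf\{f(u,w) - b \bullet w : w \in \Real{k}\} \quad \textrm{for $b \in \Real{k}$, $u \in \Real{m}$.}
\end{equation*}
If $(a,b) \in \partial f(x)$, then $f(u,w) - b \bullet w \geq f(x) - b \bullet w_{0} + a \bullet (u-u_{0})$ for all $(u,w)$. Hence, for $b \in Q$, the convex function $\phi_{b}$ is real valued and $\phi_{b}(u_{0}) = f(x) - b \bullet w_{0}$. Choose $b \in \mathbf{Q}^{k}$ and a rational $s>0$ such that $b, b+se_{1}, \ldots, b+se_{k}$ belong to $Q$. Then
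\begin{equation*}
w_{0} \bullet e_{j} = s^{-1}\big(\phi_{b}(u_{0}) - \phi_{b+se_{j}}(u_{0})\big) \quad \textrm{for $j = 1,\ldots,k$.}
\end{equation*}
Thus $x$ lies on the graph of one of countably many maps $\psi : \Real{m} \to \Real{k}$ whose components are differences of real valued convex functions. Let $\Gamma$ be the union of these closed graphs. By (C), the sets on which $\psi$ agrees with suitable countably many maps of class $\mathcal{C}^{2}$ cover $\Real{m}$ up to an $\Leb{m}$ null set. The part of the graph above that null set is $\Haus{m}$ null, because $\psi$ is locally Lipschitzian.
\end{proof}

\subsection{Entropic transport}

\emph{This material is standard; see \cite{Leo14,Nut22} for the general theory and its history.}

\begin{Lemma}[Schr\"odinger system]\label{schroedinger}
Let $\mu$ be a Radon probability measure with $\spt \mu \subseteq B$, and $\eps>0$. There are a smooth convex function $f : \Real{n} \to \Real{}$, with $|f(0)| \leq 1$ and $|\nabla f| \leq 1$, and a continuous function $g : B \to \Real{}$ such that
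\begin{equation*}
p(x,y) = \exp\big(\eps^{-2}(x \bullet y - f(x) - g(y))\big)
\end{equation*}
satisfies
\begin{equation}\label{marginals}
\int p(x,y)\, d\nu y = 1 \;\; \textrm{for all $x \in \Real{n}$}, \qquad \int p(x,y)\, d\mu x = 1 \;\; \textrm{for all $y \in B$}.
\end{equation}
Moreover, for $x,v \in \Real{n}$ and $y \in B$,
\begin{gather}
\nabla_{x}p(x,y) = \eps^{-2}(y - \nabla f(x))\, p(x,y), \label{gradient}\\
\eps^{2}\Der^{2}f(x)(v,v) = \int \big(v \bullet (y - \nabla f(x))\big)^{2} p(x,y)\, d\nu y. \label{hessian}
\end{gather}
\end{Lemma}

\begin{proof}
For $\sigma \in \{\mu,\nu\}$ and a function $g$ continuous on $B$, let
\begin{equation*}
L_{\sigma}g(x) = \eps^{2}\log \int \exp\big(\eps^{-2}(x \bullet y - g(y))\big)\, d\sigma y \quad \textrm{for $x \in \Real{n}$.}
\end{equation*}
This function is smooth, $\Lip L_{\sigma}g \leq 1$, and $|L_{\sigma}g - L_{\sigma}g'| \leq \sup_{B}|g-g'|$. The functions $g$ on $B$ with $\Lip g \leq 1$ and $g(0)=0$ form a compact convex subset of $\mathcal{C}(B)$, which is mapped continuously into itself by $g \mapsto L_{\mu}L_{\nu}g - (L_{\mu}L_{\nu}g)(0)$. Let $g$ be a fixed point, given by Schauder's theorem, and $f = L_{\nu}g$. Then $|f(0)| \leq \sup |g| \leq 1$ and the first equation in \eqref{marginals} holds. As $L_{\mu}f - g$ is constant on $B$, the second integral in \eqref{marginals} does not depend on $y$, and it equals $1$ by Fubini's theorem.

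Equation \eqref{gradient} is immediate. Differentiating the first equation in \eqref{marginals} in the direction $v$ gives $\int v \bullet (y - \nabla f(x))\, p(x,y)\, d\nu y = 0$. Differentiating once more gives \eqref{hessian}, which shows that $f$ is convex.
\end{proof}

\begin{Lemma}\label{concentration}
Let $\mu$ be as in \ref{schroedinger}, and let $f_{i}$, $p_{i}$ be given by \ref{schroedinger} for a sequence $\eps_{i} \to 0$. After passing to a subsequence, $f_{i}$ converges pointwise to a convex function $f : \Real{n} \to \Real{}$, and
\begin{equation*}
\lim_{i \to \infty}\int_{B \sim U} p_{i}(x,y)\, d\nu y = 0
\end{equation*}
whenever $x \in \Real{n}$ and $U$ is an open set containing $\partial f(x)$.
\end{Lemma}

\begin{proof}
The Arzel\`a--Ascoli theorem gives the subsequence and $f$. If $y_{0} \in B \sim U$, then $y_{0} \notin \partial f(x)$, so $f(z) - f(x) - (z-x) \bullet y_{0} < 0$ for some $z$. Hence there are $\eta>0$ and a neighbourhood $N$ of $y_{0}$ in $B$ such that, for $y \in N$ and large $i$,
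\begin{equation*}
\frac{p_{i}(x,y)}{p_{i}(z,y)} = \exp\big(\eps_{i}^{-2}(f_{i}(z) - f_{i}(x) - (z-x) \bullet y)\big) \leq \exp(-\eta \eps_{i}^{-2}).
\end{equation*}
Since $\int p_{i}(z,y)\, d\nu y = 1$, we get $\int_{N}p_{i}(x,y)\, d\nu y \to 0$. Finitely many such $N$ cover the compact set $B \sim U$.
\end{proof}

\section{A sufficient condition for $\mathcal{C}^{2}$ rectifiability for varifolds}

We now carry out the three steps described in the introduction. Theorem \ref{general} will follow by localization.

\begin{Lemma}[Main Lemma]\label{main lemma}
Let $V$ be an $m$ dimensional varifold in $\Real{n}$ with
\begin{equation*}
\spt\|V\| \subseteq B, \qquad \|V\|(\Real{n}) = 1, \qquad M = \|\delta V\|(\Real{n}) < \infty.
\end{equation*}
Then there is a convex function $f : \Real{n} \to \Real{}$ such that $\|V\|(E)=0$ for every Borel set
\begin{equation*}
E \subseteq \{x : \updens(\|V\|,x) > 0 \textrm{ and } \dim \partial f(x) < n-m\}.
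\end{equation*}
\end{Lemma}

\begin{proof}
Take $\eps_{i}$, $f_{i}$, $p_{i}$ and $f$ from \ref{concentration} with $\mu = \|V\|$. Let $\pi_{i}$ be the measure on $Z = \Real{n} \times \mathbf{G}(n,m) \times B$ with density $p_{i}(x,y)$ with respect to $V \times \nu$. By \eqref{marginals} it is a probability measure whose projection onto $\Real{n}$ is $\|V\|$. Abbreviate
\begin{equation*}
\Theta(x) = \updens(\|V\|,x), \qquad \tau_{i}(x,T,y) = |T_{\natural}(y - \nabla f_{i}(x))|,
\end{equation*}
and fix $0<K<\infty$.

\emph{Step 1: the width along $T$.} We sum \eqref{hessian} over an orthonormal basis of $T$ and integrate with respect to $V$. Since $|\nabla f_{i}| \leq 1$, we obtain
\begin{equation}\label{width}
\int \tau_{i}^{2}\, d\pi_{i} = \eps_{i}^{2}\, \delta V(\nabla f_{i}) \leq M\eps_{i}^{2}.
\end{equation}
In particular $\pi_{i}\{\tau_{i} > K\eps_{i}\} \leq MK^{-2}$.

\emph{Step 2: the size of $p_{i}$.} For $y \in B$ the varifold $W_{y} = p_{i}(\cdot,y)V$ has total mass $1$ by \eqref{marginals}, and upper density $p_{i}(\cdot,y)\Theta$ by \eqref{density}. By \eqref{product} and \eqref{gradient},
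\begin{equation*}
\|\delta W_{y}\|(\Real{n}) \leq \int p_{i}(x,y)\, d\|\delta V\|x + \eps_{i}^{-2}\int \tau_{i}(x,T,y)\, p_{i}(x,y)\, dV(x,T).
\end{equation*}
We integrate the right hand side with respect to $\nu$. The first term gives $M$, because the first equation in \eqref{marginals} holds at every $x$. The second gives $\eps_{i}^{-2}\int \tau_{i}\, d\pi_{i}$, which is at most $M^{1/2}\eps_{i}^{-1}$ by \eqref{width} and the Cauchy--Schwarz inequality. Applying \ref{isoperimetric} to each $W_{y}$ with $\lambda = K\eps_{i}^{-m}$ and integrating in $y$, we therefore find
\begin{equation*}
\pi_{i}\{(x,T,y) : p_{i}(x,y)\Theta(x) \geq K\eps_{i}^{-m}\} \leq \gamma K^{-1/m}(M\eps_{i} + M^{1/2}).
\end{equation*}
Together with Step 1, this shows that the Borel sets
\begin{equation*}
G_{i} = Z \cap \{(x,T,y) : \tau_{i}(x,T,y) \leq K\eps_{i},\; p_{i}(x,y)\Theta(x) < K\eps_{i}^{-m}\}
\end{equation*}
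satisfy
\begin{equation}\label{bad}
\limsup_{i \to \infty}\pi_{i}(Z \sim G_{i}) \leq MK^{-2} + \gamma M^{1/2}K^{-1/m}.
\end{equation}

\emph{Step 3: the volume count.} Let $E$ be as in the statement and define
\begin{equation*}
G_{i}(x,T) = \{y : (x,T,y) \in G_{i}\}, \qquad q_{i}(x,T) = \int_{G_{i}(x,T)}p_{i}(x,y)\, d\nu y \leq 1.
\end{equation*}
We claim that $q_{i}(x,T) \to 0$ for all $x \in E$ and $T \in \mathbf{G}(n,m)$. If $\Theta(x) = \infty$, then $G_{i}(x,T)$ is empty, so assume $0<\Theta(x)<\infty$. Since $\dim T + \dim \partial f(x) < n$, there are a unit vector $v$ orthogonal to $T$ and a number $c$ such that $v \bullet y = c$ for all $y \in \partial f(x)$. For $\rho>0$, the open set $U = \{y : |v \bullet y - c| < \rho\}$ contains $\partial f(x)$. The set $U \cap G_{i}(x,T)$ lies in a rectangular box with $m$ sides of length $2K\eps_{i}$ parallel to $T$, one side of length $2\rho$ parallel to $v$, and $n-m-1$ sides of length $2$. On this set $p_{i}(x,\cdot) \leq K\eps_{i}^{-m}/\Theta(x)$. Hence
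\begin{equation*}
q_{i}(x,T) \leq \int_{B \sim U}p_{i}(x,y)\, d\nu y + \frac{K\eps_{i}^{-m}}{\Theta(x)} \cdot \frac{2^{n}(K\eps_{i})^{m}\rho}{\bm{\alpha}(n)}.
\end{equation*}
The first term tends to $0$ by \ref{concentration}. The second does not depend on $i$ and tends to $0$ with $\rho$. This proves the claim.

Finally,
\begin{equation*}
\|V\|(E) = \pi_{i}(E \times \mathbf{G}(n,m) \times B) \leq \int_{E \times \mathbf{G}(n,m)}q_{i}\, dV + \pi_{i}(Z \sim G_{i}).
\end{equation*}
Dominated convergence and \eqref{bad} give $\|V\|(E) \leq MK^{-2} + \gamma M^{1/2}K^{-1/m}$, and we let $K \to \infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The set $\Omega$ is a countable union of open balls $U$ of radius at most $1$ with closure in $\Omega$, so it suffices to treat $P \cap U$ for one such ball. We may assume that $U$ is centred at $0$ and meets $P$; in particular $\|V\|(U)>0$. Choose a smooth $\varphi \geq 0$ with $\{x : \varphi(x)>0\} = U$ and $\int \varphi\, d\|V\| = 1$. By \eqref{product}, Lemma \ref{main lemma} applies to $\varphi V$. Let $f$ be the resulting convex function, and let $\Gamma$ be associated with $f$ by \ref{convex}.

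At each point $x$ of the Borel set $E = (P \cap U) \sim \Gamma$ we have $\dim \partial f(x) < n-m$ and, by \eqref{density}, $\updens(\|\varphi V\|,x)>0$. Hence $\|\varphi V\|(E)=0$ by \ref{main lemma}, and $\Haus{m}(E)=0$ by (B). Since $\Gamma$ is countably $\rect{m}$ rectifiable of class $2$, so is $P \cap U$.
\end{proof}

\begin{Remark}
If $V$ in \ref{general} is rectifiable, then $\|V\|(\Omega \sim P)=0$ and $\|V\|$ vanishes on $\Haus{m}$ null sets. Therefore every rectifiable varifold of locally bounded first variation is carried by countably many submanifolds of class $\mathcal{C}^{2}$.
\end{Remark}

\section{Proof of theorem \ref{main}}

By hypothesis 1, $\|\delta V\|$ is a Radon measure. In view of \ref{general}, it only remains to check that $S \subseteq P$.

Let $a \in S$ and $r>0$ with $\mathbf{B}(a,3r) \subseteq \Omega$. Since $\|V\|(\mathbf{U}(a,r))>0$, hypothesis 2 provides $b \in \mathbf{U}(a,r)$ with $\bm{\Theta}^{m}(\|V\|,b) \geq \theta$. Applying (A) at $b$ with $\kappa = h$ and $R = 2r$, we get
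\begin{equation*}
\|V\|(\mathbf{B}(a,2r)) \geq \|V\|(\mathbf{B}(b,r)) \geq e^{-hr}\theta\, \bm{\alpha}(m)r^{m}.
\end{equation*}
Letting $r \to 0$ gives $\updens(\|V\|,a) \geq 2^{-m}\theta > 0$, that is $a \in P$. \qed

\end{document}
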